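\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm, enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\tor}{Tor}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}

\title{Hyperplanes, graded Betti numbers, and the lower bound theorem for cubical polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 1993 Jockusch conjectured a cubical analog of Barnette's Lower Bound Theorem: among cubical $d$-polytopes with a given number of vertices, the stacked ones have the fewest faces of every dimension. In particular, a cubical $d$-polytope with $n$ vertices should have at least $\frac{d+1}{2}n-2^{d-1}$ edges. We prove this conjecture for all $d\geq 3$, and we do so for all cubical normal pseudomanifolds. We also show that for $d\geq 4$ the stacked cubical spheres are the only complexes that attain any of the bounds. Finally, we prove the cubical Generalized Lower Bound Conjecture for spheres in which no hyperplane has two edges at the same vertex; this class contains all spheres that are subcomplexes of a cube.
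\end{abstract}

\section{Introduction}
How few faces can a cubical polytope with a prescribed number of vertices have? For simplicial polytopes, the answer is Barnette's Lower Bound Theorem \cite{Barnette}. Kalai \cite{Kalai87} explained that theorem by means of stresses, and the theory that grew out of his proof now includes the Generalized Lower Bound Theorem and its refinements; see Murai, Novik, and Zheng \cite{MNZ}, whose paper is our starting point. The purpose of the present paper is to settle the cubical question. Definitions are collected in Section 2.

The conjectured minimizers are built from a $d$-cube by repeatedly attaching a new $d$-cube along a boundary facet. We call the boundary of the resulting complex a {\em stacked cubical sphere}. These spheres are boundaries of polytopes, also known as capped cubical polytopes. For $d\geq3$, a stacked cubical $(d-1)$-sphere with $n$ vertices has $\varphi_k(d,n)$ faces of dimension $k$, where
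\begin{align*}
\varphi_k(d,n)&=2^{d-k}\binom dk+\Big(\frac{n}{2^{d-1}}-2\Big)\Big(2^{d-k}\binom dk-2^{d-k-1}\binom{d-1}{k}\Big) \quad (1\leq k\leq d-2),\\
\varphi_{d-1}(d,n)&=2d+\Big(\frac{n}{2^{d-1}}-2\Big)(2d-2).
\end{align*}
The following conjecture goes back to Jockusch \cite{Jockusch}; see also \cite{BBC,KNN}.

\begin{conjecture}\label{conj:Jockusch}
Let $d\geq 3$ and let $P$ be a cubical $d$-polytope with $n$ vertices. Then $f_k(P)\geq\varphi_k(d,n)$ for all $1\leq k\leq d-1$. In particular, $f_1(P)\geq \frac{d+1}{2}n-2^{d-1}$.
\end{conjecture}

It is useful to rephrase this in terms of Adin's cubical $g$-numbers $g^c_k$ \cite{Adin}. One has $g_1^c=f_0-2^d$ and $g_2^c=2f_1-(d+1)f_0+2^d$, so the inequality on edges says that $g_2^c\geq 0$. It is thus a case of the cubical Generalized Lower Bound Conjecture, which was raised by Adin and studied by Babson, Billera, and Chan \cite{BBC}.

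\begin{conjecture}\label{conj:Adin}
Every cubical $(d-1)$-sphere satisfies $g^c_k\geq 0$ for all $1\leq k\leq d/2$.
\end{conjecture}

Blind and Blind \cite{BlindBlind} proved that a cubical $d$-polytope has at least as many faces of each dimension as the $d$-cube. Klee \cite{Klee} extended the inequality $g_1^c\geq0$ to pseudomanifolds, and he verified Conjecture \ref{conj:Adin} for $d=5$ and for some special classes of spheres. Kalai, Nevo, and Novik \cite{KNN} proposed an approach to Conjecture \ref{conj:Jockusch} through bipartite rigidity. Adin, Kalmanovich, and Nevo \cite{AKN} showed that the cone predicted by Conjecture \ref{conj:Adin} cannot be replaced by a smaller closed cone, even for polytopes. To our knowledge, Conjecture \ref{conj:Jockusch} was open already for $d=4$. Our main result proves it and identifies the minimizers.

\begin{theorem}\label{thm:main}
Let $d\geq 3$ and let $Q$ be a cubical $(d-1)$-pseudomanifold with $n$ vertices.
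\begin{enumerate}[(1)]
\item $f_1(Q)\geq \frac{d+1}{2}n-2^{d-1}$.
\item If $Q$ is normal, then $f_k(Q)\geq\varphi_k(d,n)$ for all $1\leq k\leq d-1$.
\item If $Q$ is normal and $d\geq 4$, then $f_k(Q)=\varphi_k(d,n)$ for some $1\leq k\leq d-1$ if and only if $Q$ is a stacked cubical sphere.
\end{enumerate}
\end{theorem}

In the simplicial case one argues by induction through vertex links. The links of a cubical complex are not cubical, and we use its hyperplanes instead. The neighborhood of a hyperplane looks like a prism over a cubical complex of smaller dimension, and passing to a prism raises the coefficient $d/2$ to $(d+1)/2$. The difficulty is that this prism is only immersed: hyperplanes can cross themselves, even in polytopes \cite{SchwartzZiegler}. We therefore prove a stronger, relative inequality (Theorem \ref{thm:relative}). The relative inequality can be pushed forward along an immersion by considering the level sets of its multiplicity function.

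For part (3), we show that the hyperplanes of a minimizer are embedded. This allows us to compare the topology of $Q$ with the graded Betti numbers of its vertex links. Those numbers are in turn controlled by the spaces of affine stresses, through the theorem of Migliore and Nagel \cite{MiglioreNagel} that is also the main tool of \cite{MNZ}. The same comparison works in higher degrees and gives our second result.

\begin{theorem}\label{thm:generalized}
Let $d\geq4$ and let $Q$ be a cubical $(d-1)$-sphere in which no two edges of the same hyperplane share a vertex. Then $g_k^c(Q)\geq 0$ for all $1\leq k\leq d/2$. In particular, Conjecture \ref{conj:Adin} holds for all spheres that are subcomplexes of a cube.
\end{theorem}

We do not prove Conjecture \ref{conj:Adin} in full; see Remark \ref{rem:open} for the cases that remain.

The paper is organized as follows. Section 2 reviews cubical complexes, their $g$-numbers, and the commutative algebra we need. Section 3 proves part (1) of Theorem \ref{thm:main}; it is elementary and depends only on Section 2.1. Section 4 contains the proofs of part (2) and of Theorem \ref{thm:generalized}. Part (3) is proved in Section 5.

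\section{Preparing the ground}
\subsection{Cubical complexes and their hyperplanes}
A {\em cubical complex} $Q$ on a finite vertex set $V=V(Q)$ is a family of subsets of $V$, called {\em faces}, that contains all singletons and is closed under intersection, and in which the faces contained in any nonempty face form the face lattice of a cube. The boundary complex of a cubical polytope is an example. Faces of dimension $1$ and $2$ are {\em edges} and {\em squares}, and $f_k(Q)$ is the number of $k$-dimensional faces. We call $Q$ a {\em cubical $(d-1)$-sphere} if its geometric realization is homeomorphic to a $(d-1)$-sphere.

The faces containing a nonempty face $\sigma$ form the face poset of a simplicial complex $\lk(\sigma)$, the {\em link} of $\sigma$. The vertices of $\lk(v)$ are the $\deg v$ edges at $v$, and two of them are adjacent if they lie in a square. That square is unique, because $Q$ is closed under intersection.

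We say that $Q$ is a {\em weak $(d-1)$-pseudomanifold} if all maximal faces ({\em facets}) have dimension $d-1$ and each $(d-2)$-face ({\em ridge}) lies in exactly two facets. Two facets are {\em adjacent} if they share a ridge. A {\em strong component} of $Q$ is the subcomplex generated by a connected component of this adjacency relation. A {\em pseudomanifold} is a weak pseudomanifold with one strong component. A connected weak pseudomanifold is {\em normal} if the links of all nonempty faces of dimension at most $d-3$ are connected. Such a complex is a pseudomanifold, and its vertex links are simplicial normal $(d-2)$-pseudomanifolds. Cubical spheres of positive dimension are normal, and their vertex links are homology spheres over every field.

A {\em hyperplane} of $Q$ is a class of edges under the equivalence relation generated by being opposite sides of a square. We call a hyperplane $H$ {\em simple} if no two of its edges share a vertex. We call it {\em separating} if there is a function $\chi_H:V\to\{0,1\}$ such that $H$ consists precisely of the edges on which $\chi_H$ is not constant. Every square has an even number of sides in $H$. Hence $H$ is a $1$-cocycle modulo $2$, and it is separating if and only if this cocycle is a coboundary.

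\subsection{The simplicial and cubical $g$-numbers}
Let $L$ be a $(d-2)$-dimensional simplicial complex with $N$ vertices. Its $h$-numbers are given by $\sum_j h_j(L)t^{d-1-j}=\sum_j f_{j-1}(L)(t-1)^{d-1-j}$. We put $g_0(L)=1$ and $g_j(L)=h_j(L)-h_{j-1}(L)$. Thus
\[
g_1(L)=N-d \quad\mbox{and}\quad g_2(L)=f_1(L)-(d-1)N+\binom d2 .
\]
A {\em stacked ball} is obtained from a simplex by repeatedly attaching a new simplex along a boundary facet, and a {\em stacked simplicial sphere} is the boundary of such a ball. We use the simplicial Lower Bound Theorem in the following generality; see \cite{Barnette,Kalai87,Fogelsanger,Tay}.

\begin{theorem}\label{thm:LBT}
Let $L$ be a simplicial normal $(d-2)$-pseudomanifold, where $d\geq4$. Then the graph of $L$ is generically rigid in $\R^{d-1}$, and every face number of $L$ is at least that of a stacked simplicial $(d-2)$-sphere with the same number of vertices. If $d\geq 5$ and $g_2(L)=0$, then $L$ is stacked.
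\end{theorem}

For a $(d-1)$-dimensional cubical complex $Q$, Adin's $h$-numbers \cite{Adin} are determined by $h_0^c=2^{d-1}$ and $h^c_k+h^c_{k+1}=\sum_{v}h_k(\lk(v))$. (This description in terms of links is due to Hetyei.) Setting $g_k^c=h^c_k-h^c_{k-1}$, we obtain
\begin{equation}\label{eq:gc}
g^c_{k+1}(Q)=\sum_{v\in V}\sum_{j=0}^k(-1)^{k-j}g_j(\lk(v))-(-1)^k2^d .
\end{equation}

\subsection{Affine stresses and graded Betti numbers}
Let $L$ be as above, let $R=\R[x_1,\dots,x_N]$, and let $I_L\subset R$ be the Stanley--Reisner ideal of $L$. Choose a generic map from the vertices of $L$ to $\R^{d-1}$. Its coordinates define linear forms $\theta_1,\dots,\theta_{d-1}$, and we let $\theta_d=x_1+\dots+x_N$. Put
\[
B(L)=R/\big(I_L+(\theta_1,\dots,\theta_d)\big).
\]
The dual of $B(L)_j$ is the space of affine $j$-stresses of $L$. For $j=2$ this is the usual space of stresses of the graph; see \cite{Lee} and \cite[Section 2.3]{MNZ}.

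We say that $L$ {\em satisfies $(*_k)$} if, for every $1\leq i\leq d$, multiplication by $\theta_i$ on $R/(I_L+(\theta_1,\dots,\theta_{i-1}))$ is injective on the graded parts of degree at most $k$. In this case $\dim B(L)_j=g_j(L)$ for all $j\leq k+1$.

\begin{lemma}\label{lem:injective}
Let $d\geq4$.
\begin{enumerate}[(1)]
\item Every simplicial normal $(d-2)$-pseudomanifold satisfies $(*_1)$.
\item Every $\Z/2\Z$-homology $(d-2)$-sphere satisfies $(*_k)$ for $k\leq\lfloor d/2\rfloor-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), the forms $\theta_i$ are linearly independent since $N\geq d$. The degree $2$ part of $R/I_L$ has dimension $N+f_1(L)$, and dividing by $\theta_i$ lowers the dimension of the degree $2$ part by at most $N-i+1$. By rigidity,
\[
\dim B(L)_2=g_2(L)=N+f_1(L)-\sum_{i=1}^d(N-i+1).
\]
So each step lowers the dimension by the maximal amount, as required. Part (2) is the Cohen--Macaulay property together with the algebraic $g$-theorem \cite{Adiprasito,PapadakisPetrotou,KaruXiao}; see \cite[Theorem 1.3]{KaruXiao} and \cite[Theorem 2.1]{MNZ}.
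\end{proof}

For a finitely generated graded module $M$ over a polynomial ring $S$, let $\beta_{i,j}(M)=\dim\tor^S_i(M,\R)_j$. We write $b_j(M)=\sum_i\beta_{i,i+j}(M)$ for the sum of the $j$th row of the Betti table. We regard $R/I_L$ as an $R$-module, and $B(L)$ as a module over $R/(\theta_1,\dots,\theta_d)$, a polynomial ring in $N-d$ variables. By Hochster's formula (see \cite{Stanley}),
\begin{equation}\label{eq:Hochster}
b_j(R/I_L)=\sum_{W\subseteq V(L)}\dim\tilde H_{j-1}(L_W;\R),
\end{equation}
where $L_W$ is the subcomplex induced by $W$. Applying \cite[Lemma 2.7]{MNZ}, which is derived from \cite[Lemma 8.3]{MiglioreNagel}, to $\theta_1,\dots,\theta_d$ in turn gives the following.

\begin{lemma}\label{lem:MN}
If $L$ satisfies $(*_k)$, then for all $i$ we have $\beta_{i,i+j}(R/I_L)=\beta_{i,i+j}(B(L))$ when $j<k$, and $\beta_{i,i+k}(R/I_L)\leq\beta_{i,i+k}(B(L))$.
\end{lemma}

\section{Counting edges by means of immersed prisms}
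In this section we prove Theorem \ref{thm:main}(1). A set $U$ of vertices of a weak pseudomanifold is called an {\em anchor} if it contains a facet of every strong component. The statement that lends itself to induction is the following.

\begin{theorem}\label{thm:relative}
Let $d\geq3$, let $Q$ be a cubical weak $(d-1)$-pseudomanifold, let $U$ be an anchor of $Q$, and let $Z=V(Q)\setminus U$. Then at least $\frac{d+1}{2}|Z|$ edges of $Q$ meet $Z$.
\end{theorem}

Before giving the proof, we explain where the coefficient comes from.

\begin{example}
Let $Y$ be a cubical $(d-2)$-pseudomanifold for which the theorem holds. Let $Z$ be a set of vertices of the prism $Y\times[0,1]$ that avoids $F\times[0,1]$ for some facet $F$ of $Y$. Applying the theorem to the two copies of $Y$ gives $\frac d2|Z|$ horizontal edges that meet $Z$. The vertical edges form a perfect matching, so at least $\frac12|Z|$ of them meet $Z$. The total is $\frac{d+1}2|Z|$.
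\end{example}

The theorem fails for long cycles, so the induction has to start with surfaces.

\begin{lemma}\label{lem:surface}
Theorem \ref{thm:relative} holds for $d=3$.
\end{lemma}

\begin{proof}
Let $e$ and $f$ be the numbers of edges and squares that meet $Z$. Let $b$ be the number of pairs consisting of a square that meets $Z$ and a side of this square that lies in $U$. Every edge is in two squares, and so
\begin{equation}\label{eq:incidences}
4f=2e+b.
\end{equation}

Partition the squares that meet $Z$ into classes, using the equivalence relation generated by sharing an edge that meets $Z$. Let $c$ be the number of classes. Each class lies in one strong component, and it omits at least one square of that component because $U$ is an anchor. Its boundary modulo $2$ is therefore a nonzero $1$-cycle, and by the definition of a class all edges of this cycle lie in $U$. The cycle has at least three edges, since the graph of $Q$ is simple. It has an even number of edges, since it is a sum of $4$-cycles. Hence each class contributes at least $4$ to $b$, that is, $b\geq 4c$.

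Now consider the relative cellular chain complex $C_2\to C_1\to C_0$ over $\Z/2\Z$ spanned by the faces that meet $Z$. Every vertex is joined to $U$ by a path, so $C_1\to C_0$ has rank $|Z|$. An element of the kernel of $C_2\to C_1$ is constant on each class, so this map has rank at least $f-c$. Using \eqref{eq:incidences}, we get
\[
e-|Z|\geq f-c=\frac e2+\frac b4-c\geq\frac e2 .
\]
Thus $e\geq2|Z|$.
\end{proof}

For the inductive step we need a complex that records both sides of all hyperplanes. It is a double cover of the derivative complex of Babson and Chan \cite{BabsonChan}. A {\em half-edge} of $Q$ is a pair $(v,\epsilon)$, where $\epsilon$ is an edge and $v\in\epsilon$. If $\sigma$ is a face of positive dimension and $\tau$ is a facet of the cube $\sigma$, define
\[
[\tau,\sigma]=\{(v,\epsilon): v\in\tau,\ \epsilon \mbox{ is the edge of $\sigma$ at $v$ that is not in $\tau$}\}.
\]
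Let $Q^\sharp$ consist of all these sets and the empty set. Let $\pi(v,\epsilon)=v$, and let $\iota$ be the involution that exchanges the two half-edges of each edge. Finally, let $\Gamma$ be the graph on the set of half-edges whose edges are the two-element members of $Q^\sharp$ (the {\em horizontal} edges) and the orbits of $\iota$ (the {\em vertical} edges).

\begin{lemma}\label{lem:sharp}
Let $d\geq4$ and let $Q$ be a cubical weak $(d-1)$-pseudomanifold.
\begin{enumerate}[(1)]
\item $Q^\sharp$ is a cubical weak $(d-2)$-pseudomanifold, and $\iota$ is an automorphism of it. If $Q$ is normal, then so is each connected component of $Q^\sharp$.
\item For each half-edge $x$, the map $\pi$ sends the edges of $\Gamma$ at $x$ injectively to edges of $Q$ at $\pi(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The set $[\tau,\sigma]$ consists of all parallel translates, within the cube $\sigma$, of any one of its elements. Suppose that $[\tau,\sigma]$ and $[\tau',\sigma']$ share a half-edge $x$. Then their intersection consists of the translates of $x$ within the face $\sigma\cap\sigma'$, so it belongs to $Q^\sharp$. The members of $Q^\sharp$ contained in $[\tau,\sigma]$ correspond under $\pi$ to the faces of $\tau$. Hence $Q^\sharp$ is a cubical complex. The involution $\iota$ takes $[\tau,\sigma]$ to $[\tau^-,\sigma]$, where $\tau^-$ is the facet of $\sigma$ opposite to $\tau$.

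Each face $\sigma'\supseteq\sigma$ has exactly one facet $\tau'$ with $[\tau,\sigma]\subseteq[\tau',\sigma']$. Therefore the link of $[\tau,\sigma]$ in $Q^\sharp$ is isomorphic to the link of $\sigma$ in $Q$. The remaining claims of (1) follow.

For (2), let $x=(v,\epsilon)$. The vertical edge at $x$ is mapped to $\epsilon$. The horizontal edges at $x$ correspond to the squares containing $\epsilon$, and each is mapped to the second side of its square at $v$. These sides are distinct, as two edges at $v$ lie in at most one square.
\end{proof}

We can now carry out the induction. Its last step is the decomposition of a function into level sets, familiar from the theory of submodular functions \cite{Lovasz}.

\begin{proof}[Proof of Theorem \ref{thm:relative}]
We use induction on $d$ and, for a fixed $d$, on $|Z|$. By Lemma \ref{lem:surface} we may assume that $d\geq4$, and we may also assume that $Z\neq\emptyset$. For $Z'\subseteq Z$, let $E(Z')$ be the set of edges of $Q$ that meet $Z'$ and are contained in $U\cup Z'$. It suffices to find a nonempty $Z'\subseteq Z$ with
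\begin{equation}\label{eq:step}
|E(Z')|\geq\tfrac{d+1}2|Z'|.
\end{equation}
Indeed, $U\cup Z'$ is an anchor, so by induction at least $\frac{d+1}2|Z\setminus Z'|$ edges meet $Z\setminus Z'$, and none of them is in $E(Z')$.

Since $U$ is an anchor and $Z\neq\emptyset$, there are adjacent facets $F\subseteq U$ and $F'\not\subseteq U$. Let $\sigma=F\cap F'$, and choose opposite facets $\tau$ and $\tau^-$ of $\sigma$. Let $A$ be the union of the (one or two) strong components of $Q^\sharp$ that contain the ridges $[\tau,\sigma]$ and $[\tau^-,\sigma]$. Then $A$ is a cubical weak $(d-2)$-pseudomanifold and $\iota(A)=A$. Put
\[
\tilde Z=\{x\in V(A):\pi(x)\in Z\}.
\]
Each of the two ridges lies in a facet of the form $[\,\cdot\,,F]$ and in a facet of the form $[\,\cdot\,,F']$. The two facets of the first kind are disjoint from $\tilde Z$, so $V(A)\setminus\tilde Z$ is an anchor of $A$. The images of the two facets of the second kind cover $F'$, so $\tilde Z\neq\emptyset$.

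Let $\tilde E$ consist of the edges of $A$ that meet $\tilde Z$ and the vertical edges that meet $\tilde Z$. All of them have both ends in $V(A)$. By induction on $d$, there are at least $\frac d2|\tilde Z|$ edges of the first kind. There are at least $\frac12|\tilde Z|$ of the second. Hence $|\tilde E|\geq\frac{d+1}2|\tilde Z|$.

For $v\in Z$, let $m(v)$ be the number of vertices of $A$ over $v$, and for $t\geq1$ put
\[
Z_t=\{v\in Z:m(v)\geq t\}.
\]
Then $\sum_t|Z_t|=|\tilde Z|$. Every element of $\tilde E$ is mapped to an edge of $Q$ that meets $Z$. Suppose that such an edge $\epsilon$ has $r$ preimages in $\tilde E$, and let $v\in\epsilon\cap Z$. By Lemma \ref{lem:sharp}(2), these preimages have pairwise distinct endpoints over $v$, so $m(v)\geq r$. As this holds for every $v\in\epsilon\cap Z$, the edge $\epsilon$ belongs to $E(Z_t)$ for all $t\leq r$. Consequently,
\[
\sum_t|E(Z_t)|\ \geq\ |\tilde E|\ \geq\ \tfrac{d+1}2|\tilde Z|\ =\ \tfrac{d+1}2\sum_t|Z_t|.
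\]
Since $Z_1\neq\emptyset$ and empty level sets contribute to neither side, some nonempty $Z_t$ satisfies \eqref{eq:step}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
Apply Theorem \ref{thm:relative} with $U$ a facet of $Q$. This facet has $2^{d-1}$ vertices and $(d-1)2^{d-2}$ edges, and so
\[
f_1(Q)\geq(d-1)2^{d-2}+\tfrac{d+1}2\big(n-2^{d-1}\big)=\tfrac{d+1}2n-2^{d-1}.\qedhere
\]
\end{proof}

\section{Higher faces and the cubical $g$-numbers}
The passage from edges to all faces is a cubical version of the McMullen--Perles--Walkup reduction (see \cite{Kalai87}).

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
Fix $1\leq k\leq d-1$. The number of $(k-1)$-faces of a stacked simplicial $(d-2)$-sphere with $N$ vertices has the form $aN+a'$, where $a>0$ and $a'$ depend only on $d$ and $k$. By Theorem \ref{thm:LBT} (or trivially if $d=3$) and part (1),
\begin{equation}\label{eq:MPW}
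2^kf_k(Q)=\sum_{v}f_{k-1}(\lk(v))\geq 2af_1(Q)+a'n\geq a\big((d+1)n-2^d\big)+a'n.
\end{equation}
Attaching a cube along a facet subdivides one facet in the link of each vertex of that facet, and it creates vertices whose links are boundaries of simplices. Thus all vertex links of a stacked cubical sphere are stacked, and such a sphere gives equality throughout \eqref{eq:MPW}. The right-hand side of \eqref{eq:MPW} and $2^k\varphi_k(d,n)$ are therefore affine functions of $n$ that agree for infinitely many $n$. Hence they coincide.
\end{proof}

The rest of this section develops the two estimates behind Theorem \ref{thm:generalized}; both are needed again in Section 5. For a simplicial complex $L$ with $N$ vertices, put
\[
s_k(L)=2^{-N}\sum_{j=0}^k(-1)^{k-j}\,b_j(R/I_L).
\]
Averaging Morse inequalities and bounding the result by means of graded Betti numbers is a method introduced for simplicial manifolds by Bagchi and Datta \cite{BagchiDatta} and Murai \cite{Murai}. We combine it with the Morse theory of Bestvina and Brady \cite{BestvinaBrady}.

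\begin{proposition}\label{prop:Morse}
If all hyperplanes of a cubical complex $Q$ are simple and separating, then for every $k\geq0$,
\[
\sum_{j=0}^k(-1)^{k-j}\dim H_j(Q;\R)\ \leq\ \sum_{v\in V}s_k(\lk(v)).
\]
\end{proposition}

\begin{proof}
Choose independent uniform signs $a_H\in\{1,-1\}$, one for each hyperplane, and let $h=\sum_Ha_H\chi_H$. Distinct directions of a face belong to distinct hyperplanes, because hyperplanes are simple. So on each cube $h$ is an affine function that is not constant on any edge. In particular, $h$ has a unique maximum on each face, attained at the vertex from which all edges of that face descend.

Order the vertices by weakly increasing $h$, and filter $Q$ by the subcomplexes induced on initial segments. Let $W_v$ be the set of edges descending from $v$. The faces added together with $v$ are those whose top vertex is $v$, and they correspond to the faces of $\lk(v)_{W_v}$. The $j$th relative homology of this step is thus $\tilde H_{j-1}(\lk(v)_{W_v};\R)$. The Morse inequalities give
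\[
\sum_{j=0}^k(-1)^{k-j}\dim H_j(Q;\R)\leq\sum_{v}\sum_{j=0}^k(-1)^{k-j}\dim\tilde H_{j-1}(\lk(v)_{W_v};\R).
\]
The edges at $v$ lie in distinct hyperplanes, so $W_v$ is a uniformly random set of vertices of $\lk(v)$. Now take expectations and use \eqref{eq:Hochster}.
\end{proof}

\begin{proposition}\label{prop:link}
Let $d\geq4$ and let $L$ be a simplicial normal $(d-2)$-pseudomanifold that satisfies $(*_k)$. Then
\[
s_k(L)\leq2^{-d}\sum_{j=0}^k(-1)^{k-j}g_j(L).
\]
If $k=1$ and equality holds, then $L$ is a stacked sphere.
\end{proposition}

\begin{proof}
Write $B=B(L)$ and $g=N-d$, and let $\Lambda$ be the exterior algebra on the $g$-dimensional space $B_1$. The Koszul complex of $B$ can be written as
\[
0\to\Lambda\otimes B_0\xrightarrow{\ \delta_0\ }\Lambda\otimes B_1\xrightarrow{\ \delta_1\ }\Lambda\otimes B_2\to\cdots,
\]
and its homology at $\Lambda\otimes B_j$ has dimension $b_j(B)$. By Lemma \ref{lem:MN},
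\begin{equation}\label{eq:Koszul}
2^Ns_k(L)\leq\sum_{j=0}^k(-1)^{k-j}b_j(B)=2^g\sum_{j=0}^k(-1)^{k-j}g_j(L)-\operatorname{rank}\delta_k.
\end{equation}
This proves the inequality.

Suppose that $k=1$ and equality holds. Then $\delta_1=0$. As $B$ is generated in degree one, this forces $B_2=0$, that is, $g_2(L)=0$. If $d\geq5$, then $L$ is stacked by Theorem \ref{thm:LBT}.

If $d=4$, then $L$ is a closed surface with $3N-6$ edges, and hence a $2$-sphere. We may assume that $g\geq1$. Equality in \eqref{eq:Koszul} means that all inequalities in Lemma \ref{lem:MN} are equalities. We now argue as in the proof of \cite[Proposition 3.2]{MNZ}. The number $\beta_{g,g+1}(B)$ is the dimension of the degree one part of the socle of $B$, and this equals $g$ because $B_2=0$. By the symmetry of the Betti table of a sphere \cite[Lemma 2.8]{MNZ},
\[
\beta_{1,3}(R/I_L)=\beta_{g,g+1}(R/I_L)=g.
\]
So $L$ has $g$ missing triangles. Cutting along them writes $L$ as a connected sum of $g+1$ spheres that have $N+3g=4(g+1)$ vertices in total. Each of these spheres is the boundary of a tetrahedron, and so $L$ is stacked.
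\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:generalized}]
Since $H^1(Q;\Z/2\Z)=0$, all hyperplanes of $Q$ are separating. Let $0\leq k\leq\lfloor d/2\rfloor-1$. By Lemma \ref{lem:injective}(2) and Propositions \ref{prop:Morse} and \ref{prop:link},
\[
(-1)^k\leq2^{-d}\sum_v\sum_{j=0}^k(-1)^{k-j}g_j(\lk(v)).
\]
By \eqref{eq:gc}, this says that $g^c_{k+1}(Q)\geq0$. If $Q$ is a subcomplex of a cube, then the edges of any hyperplane of $Q$ are parallel in that cube, and so they are pairwise disjoint.
\end{proof}

\section{Every minimizer is stacked}
In this section we prove Theorem \ref{thm:main}(3). Stacked cubical spheres attain all the bounds. Conversely, by \eqref{eq:MPW}, equality for one value of $k$ implies equality for $k=1$. So throughout this section $d\geq4$, and $Q$ is a cubical normal $(d-1)$-pseudomanifold with
\begin{equation}\label{eq:tight}
2f_1(Q)=(d+1)n-2^d .
\end{equation}

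For $W\subseteq V$, let $e(W)$ be the number of edges contained in $W$, and put $\psi(W)=2e(W)-(d+1)|W|$. This function is supermodular:
\[
\psi(W)+\psi(W')\leq\psi(W\cup W')+\psi(W\cap W').
\]
By Theorem \ref{thm:relative} and \eqref{eq:tight},
\begin{equation}\label{eq:psi}
\psi(W)\leq\psi(V)=-2^d\quad\mbox{whenever $W$ contains a facet.}
\end{equation}
Moreover, $\psi(W)<0$ for every nonempty $W$. To see this, take a facet $F$ that meets $W$. Then $\psi(F)=-2^d\geq\psi(W\cup F)$, and so $\psi(W)\leq\psi(W\cap F)\leq-2|W\cap F|$.

For a hyperplane $H$, let $C(H)\subseteq V$ be the union of its edges. Let $A_H\subseteq Q^\sharp$ and $\Gamma_H\subseteq\Gamma$ be the subcomplex and the subgraph induced by the half-edges of $H$.

\begin{lemma}\label{lem:embedded}
Every hyperplane $H$ of $Q$ is simple and separating, and $\pi$ maps $\Gamma_H$ isomorphically onto the subgraph of $Q$ induced by $C(H)$. The complex $A_H$ has two connected components, which are exchanged by $\iota$, and each of them satisfies $2f_1-df_0=-2^{d-1}$.
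\end{lemma}

\begin{proof}
The complex $A_H$ is a union of connected components of $Q^\sharp$. Fix an edge of $H$. Every vertex of $A_H$ is connected in $A_H$ to one of the two half-edges of this edge. So $A_H$ is either connected or consists of two components exchanged by $\iota$. By Lemma \ref{lem:sharp}(1) and Theorem \ref{thm:main}(1), each component satisfies $2f_1-df_0\geq-2^{d-1}$. Adding the vertical edges gives
\[
2f_1(\Gamma_H)-(d+1)f_0(\Gamma_H)=2f_1(A_H)-df_0(A_H)\geq-2^d.
\]

Let $W_t$ be the set of vertices that lie in at least $t$ edges of $H$, so that $W_1=C(H)$ and $\sum_t|W_t|=f_0(\Gamma_H)$. By Lemma \ref{lem:sharp}(2), an edge of $Q$ with $r$ preimages in $\Gamma_H$ is contained in $W_r$. Hence $f_1(\Gamma_H)\leq\sum_te(W_t)$, and
\[
-2^d\leq2f_1(\Gamma_H)-(d+1)f_0(\Gamma_H)\leq\sum_{t\geq1}\psi(W_t).
\]
The set $W_1$ contains a facet, so $\psi(W_1)\leq-2^d$, while every nonempty $W_t$ has $\psi(W_t)<0$. It follows that $W_2=\emptyset$ and that all the inequalities above are equalities. This proves every claim except that $H$ is separating.

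If $H$ were not separating, the cocycle $H$ would define a connected double cover of $Q$. This cover would be a cubical normal pseudomanifold with $2f_1-(d+1)f_0=-2^{d+1}$, contrary to Theorem \ref{thm:main}(1).
\end{proof}

\begin{lemma}\label{lem:stackedlinks}
All vertex links of $Q$ are stacked spheres.
\end{lemma}

\begin{proof}
By Lemmas \ref{lem:injective}(1) and \ref{lem:embedded}, Propositions \ref{prop:Morse} and \ref{prop:link} apply with $k=1$. Together with \eqref{eq:tight} they give
\[
-1\leq\sum_vs_1(\lk(v))\leq2^{-d}\sum_v(\deg v-d-1)=-1.
\]
So every link attains equality in Proposition \ref{prop:link}.
\end{proof}

It remains to assemble the stacked balls bounded by the links into cubes. As $H$ is simple, its edges define an involution $\rho_H$ of $C(H)$. We say that distinct hyperplanes $H$ and $H'$ {\em cross} if some square has sides in both.

\begin{lemma}\label{lem:commute}
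Suppose that $H$ and $H'$ cross, and let $W=C(H)\cap C(H')$. Then $\rho_H$ and $\rho_{H'}$ preserve $W$ and commute on $W$. At every vertex of $W$, the edge of $H$ and the edge of $H'$ lie in a square.
\end{lemma}

\begin{proof}
Let $F$ be a facet containing a square with sides in both $H$ and $H'$. Then $F\subseteq W$. By Lemma \ref{lem:embedded}, $\psi(C(H))=\psi(C(H'))=-2^d$. Supermodularity and \eqref{eq:psi} then yield $\psi(W)\geq-2^d$.

Let $Y$ be a component of $A_H$. Lemma \ref{lem:embedded} identifies the subgraph induced by $C(H)$ with the graph of $Y\times[0,1]$. Write $W=(W^0\times\{0\})\cup(W^1\times\{1\})$. As $F\subseteq W$, each of $W^0$ and $W^1$ contains a facet of $Y$. By Theorem \ref{thm:relative} applied to $Y$,
\[
2e(W^j)-d|W^j|\leq2f_1(Y)-df_0(Y)=-2^{d-1}\quad\mbox{for } j=0,1.
\]
The set $W$ contains exactly $|W^0\cap W^1|$ vertical edges, and therefore
\[
\psi(W)\leq-2^d+2|W^0\cap W^1|-|W^0|-|W^1|.
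\]
Hence $W^0=W^1$, which means that $\rho_H$ preserves $W$. By symmetry, so does $\rho_{H'}$.

Let $w\in W$. The edge from $w$ to $\rho_{H'}(w)$ lies in $C(H)$ but not in $H$, so it is the image of a horizontal edge of $\Gamma_H$. Thus it is a side of a square that also contains the edges of $H$ at its two ends. The fourth side of this square belongs to $H'$, and so $\rho_H\rho_{H'}(w)=\rho_{H'}\rho_H(w)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(3)]
Consider a clique of size $k$ in the graph of $\lk(v)$. Its elements lie in pairwise crossing hyperplanes $H_1,\dots,H_k$. By Lemma \ref{lem:commute}, the involutions $\rho_{H_j}$ preserve $\bigcap_jC(H_j)$ and commute on it. Since $\rho_{H_j}$ changes the value of $\chi_{H_j}$ and of no other $\chi_H$, the orbit of $v$ has $2^k$ elements and determines the set $\{H_1,\dots,H_k\}$. We give this orbit the evident structure of a $k$-cube and call it a {\em $k$-box}.

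By Lemma \ref{lem:commute} again, the edges of $H_1,\dots,H_k$ at any other vertex of the box form a clique in the link of that vertex. Thus, for every vertex $w$, the $k$-boxes containing $w$ correspond bijectively to the $k$-cliques of $\lk(w)$. The faces of $Q$ containing $w$ are the boxes whose cliques are faces of $\lk(w)$.

By Lemma \ref{lem:stackedlinks}, $\lk(w)$ bounds a stacked $(d-1)$-ball with $t_w=\deg w-d+1$ facets. As $d\geq4$, the faces of this ball are exactly the cliques of $\lk(w)$. Hence $w$ lies in $t_w$ boxes of dimension $d$. A $(d-1)$-box at $w$ lies in one of them if it is a facet of $Q$, and in two of them otherwise. There are $t_w-1$ boxes of the latter kind at $w$, and they join the $d$-boxes at $w$ into a tree.

Let $T$ be the graph whose nodes are the $d$-boxes and whose edges are the $(d-1)$-boxes that are not faces of $Q$. It is connected, since $Q$ is connected and every edge of $Q$ lies in a $d$-box. Double counting and \eqref{eq:tight} give
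\[
2^df_0(T)=\sum_wt_w=2n-2^d\quad\mbox{and}\quad 2^{d-1}f_1(T)=\sum_w(t_w-1)=n-2^d.
\]
So $f_1(T)=f_0(T)-1$, and $T$ is a tree.

Glue disjoint copies of the $d$-boxes along the edges of $T$. The boundary of the resulting complex is a stacked cubical sphere with $2^{d-1}(f_0(T)+1)=n$ vertices. The natural map from its vertex set to $V$ is surjective, and hence bijective. It takes the facets of this sphere onto the $(d-1)$-boxes that lie in only one $d$-box, and these are the facets of $Q$. Thus $Q$ is a stacked cubical sphere.
\end{proof}

\begin{remark}\label{rem:open}
Let $Q$ be any cubical $(d-1)$-sphere. Then $g_1^c(Q)\geq0$ by \cite{Klee} and $g_2^c(Q)\geq0$ by Theorem \ref{thm:main}. If $d=2m+1$, the symmetry $h^c_k=h^c_{d-k}$ of \cite{Adin} gives $g^c_m(Q)=\sum_vg_m(\lk(v))$, which is nonnegative by the $g$-theorem. Hence Conjecture \ref{conj:Adin} holds for $d\leq5$ and for $d=7$. The cases left open are $3\leq k\leq d/2$ with $d\neq2k+1$, for spheres that have a non-simple hyperplane. The first of them is the inequality $g_3^c\geq0$ for cubical $5$-spheres.
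\end{remark}

\end{document}
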